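\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Branched Cover Theorem}
\newtheorem*{icor}{Corollary}
\newtheorem*{class}{Classification Theorem}
\newcommand{\bd}{\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\wt}{\widetilde}

\title{Coloured links and branched covers in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a map between closed connected oriented PL $n$--manifolds, $n\ge4$, is homotopic to a branched cover provided that it is surjective on fundamental groups and has degree at least $n$. In particular every such manifold is an $n$--fold simple branched cover of $S^n$. This extends the theorems of Hilden, Hirsch and Montesinos ($n=3$) and of Piergallini ($n=4$) to all dimensions. The number $n$ is best possible.

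A simple cover is described by a singular link coloured by the rack of transpositions. We classify these links up to cobordism whenever the number of sheets exceeds the dimension.

\medskip
\noindent{\bf AMS Classification}\quad 57M12; 57Q20, 57Q45, 57Q60
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Our purpose is to prove the following existence theorem. Throughout, manifolds are compact, oriented and piecewise linear (PL).

\begin{main}
Let $M$ and $N$ be connected $n$--manifolds, $n\ge4$. Let $f\colon(M,\bd M)\to(N,\bd N)$ be a map of degree $d$ which restricts to a branched cover of the (possibly empty) boundaries. If
$$d\ \ge\ n\,[\pi_1N:f_*\pi_1M],$$
then $f$ is homotopic rel $\bd M$ to a branched cover. This cover can be taken to be simple if $f|\bd M$ is simple.
\end{main}

The case of most interest is that of the sphere.

\begin{icor}
Every closed connected $n$--manifold, $n\ge2$, is a simple $n$--fold branched cover of $S^n$.
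\end{icor}

\begin{proof}
For $n\ge4$ apply the theorem to any map of degree $n$ to $S^n$. Corollary \ref{sphere} gives a proof which includes $n=2,3$.
\end{proof}

The bound cannot be lowered in any dimension, because Berstein and Edmonds \cite{BE1} showed that a branched cover from the $n$--torus to $S^n$ has degree at least $n$.

These are results about coloured links. Fenn, Rourke and Sanderson \cite{FRS} proved that framed codimension 2 links in $\mathbb R^n$ with a representation in a rack $X$ are classified up to cobordism by $\pi_{n-1}(BX)$, where $BX$ is the rack space. Their three colour rack is the case $d=3$ of the rack $X_d$ of transpositions of $d$ letters. A link with a representation in $X_d$ is the branch set and monodromy of a simple $d$--fold cover, so it presents an $n$--manifold. One would like to know which manifolds can be presented in this way, and when two presentations are equivalent.

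In high dimensions the links must be allowed to have singularities, since some manifolds do not cover the sphere with locally flat branch set \cite{BE1}. By a {\sl singular link in $N$ coloured by $X_d$} we therefore mean the branch set and monodromy of a simple $d$--fold cover of $N$ by a manifold. These data determine the cover \cite{Fox}. A {\sl cobordism} is such a link in $N\times I$. A {\sl concordance} between covers $M\to N$ is a cover $M\times I\to N\times I$ which restricts to them at the ends; for simple covers we ask that it be simple. The singular counterpart of the theorem of \cite{FRS} is as follows.

\begin{class}
Let $N$ be a closed connected $n$--manifold, $n\ge2$, and let $d>n$.
\begin{enumerate}
\item[\rm(1)] Passing from a link to its cover gives a bijection from the cobordism classes of singular links in $N$ coloured by $X_d$ to the elements of degree $d$ in the oriented PL bordism group $\Omega_n^{SPL}(N)$. For $N=S^n$ the cobordism classes thus correspond to the elements of $\Omega_n^{SPL}$.
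\item[\rm(2)] Let $n\ge4$ and let $M$ be a closed connected $n$--manifold. The concordance classes of $\pi_1$--surjective simple $d$--fold covers $M\to N$ correspond bijectively to the homotopy classes of $\pi_1$--surjective maps of degree $d$.
\end{enumerate}
\end{class}

The proofs rest on one operation, which lowers the degree of a cover by one. Suppose that $M\to S^n$ has a fundamental domain which is an embedded ball. Cut this ball out and close up the hole using the covering map. The resulting manifold is again $M$. To find the ball we lift the vertices of a triangulation of $S^n$ so that the lifts span a tree. This is a colouring problem, and it can be solved when there are as many sheets as an $n$--simplex has vertices. So the degree can be lowered until it reaches $n$.

The paper is arranged as follows.

Section 1, ``{\sl Basic definitions}'', introduces the generic covers, a class which the operation preserves. The operation is described in section 2, ``{\sl Removing a sheet}'', and the colouring problem is solved in section 3, ``{\sl Selections and trees}''. In section 4, ``{\sl Generic covers}'', the operation is used in lower dimensions to make an arbitrary cover generic. Section 5, ``{\sl Covers of the ball}'', treats the case in which the target is a ball or a sphere. The two theorems above are deduced in section 6, ``{\sl General targets and classification}''.

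Alexander \cite{Al} proved in 1920 that every closed $n$--manifold is a branched cover of $S^n$, with no bound on the degree. The Corollary is due to Hilden, Hirsch and Montesinos \cite{Hil,Hir,Mo} for $n=3$ and to Piergallini \cite{Pi} for $n=4$. The extension theorem for balls (theorem \ref{ball}) goes back in these dimensions to Berstein and Edmonds \cite{BE2} and to Piergallini and Zuddas \cite{PZ1}. These low-dimensional results give more information about the branch set than ours do. The 3--dimensional analogue of the Branched Cover Theorem is due to Edmonds \cite{Ed}, and several 4--dimensional targets are treated in \cite{PZ2}. For $n\ge5$ we know of no earlier bound on the degree which depends only on $n$.

Two ideas are borrowed. The removal of folds in section 5 is Alexander's. Lemma \ref{colour} is a variant of a known extension lemma for coloured triangulations \cite{GO,IJ,IKN}.

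\section{Basic definitions}

We use the standard theory of collars, regular neighbourhoods and handles as found in \cite{RS}. Manifolds need not be connected.

\subsection*{Branched covers}

Let $f\colon M\to N$ be a PL map of $n$--manifolds with $f^{-1}(\bd N)=\bd M$, and choose triangulations $\wt K$ of $M$ and $K$ of $N$ which make it simplicial. We call $f$ a {\sl branched cover}, or just a {\sl cover}, if it maps each $n$--simplex onto an $n$--simplex preserving orientation. The simplexes of $\wt K$ over a simplex $\sigma$ are the {\sl lifts} of $\sigma$. Any subdivision of $K$ lifts to a subdivision of $\wt K$, and we always subdivide in this way.

Two $n$--simplexes with a common $(n-1)$--face have different images. Hence $f$ is an ordinary covering away from the $(n-2)$--skeleton. We always require the number $d$ of lifts of an $n$--simplex, the {\sl degree}, to be the same over all components of $N$.

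Let $x\in M$. The {\sl local degree} at $x$ is the number of lifts containing $x$ of an $n$--simplex containing $f(x)$. It does not depend on that simplex, since any two such are joined through $(n-1)$--faces containing $f(x)$. The local degrees over a point of $N$ add up to $d$. We call $x$ {\sl regular} if its local degree is 1. In that case {\sl every simplex containing $f(x)$ has exactly one lift containing $x$}. A lift is {\sl regular} if its interior points are regular.

The restriction $f|\bd M$ is a cover with the same local degrees as $f$. The same holds for the restriction over a codimension 0 submanifold whose preimage is a manifold. Covers can be glued along their boundaries and multiplied by an interval, and the cone on a cover of spheres is a cover of balls.

\subsection*{Simple and generic covers}

The {\sl defect} of $f$ at $y\in N$ is
$$\nu(y)=d-\#\{\text{regular points of }f^{-1}(y)\}.$$
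It is constant on the interior of each simplex, and it is additive for disjoint unions of covers of $N$.

{\bf Definition}\quad A cover is {\sl generic} if
$$\dim\{y\in N:\nu(y)\ge k\}\le n-k\qquad\text{for all }k\ge1,$$
and the same holds for its restriction to the boundary, with $n-1$ in place of $n$. A set of negative dimension is empty. A cover is {\sl simple} if these conditions hold for $k=3$.

Thus a cover is simple when the monodromy around each codimension 2 simplex of the branch set is a transposition. Generic covers are simple. In a generic cover each $j$--simplex has at least $d-n+j$ regular lifts. Products with an interval, and gluing along boundary components, preserve genericity.

\subsection*{Dual cells}

Write $K'$ for the barycentric subdivision of $K$ and $D(\sigma)\subset K'$ for the cell dual to $\sigma$. For a vertex $v$, the cell $D(v)$ consists of the points whose $v$--coordinate is at least as large as every other barycentric coordinate. The cells $D(\sigma)$, together with the dual cells of $\bd K$, decompose $N$ into balls, and likewise for $M$.

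The preimage of a dual cell $D$ is a disjoint union of dual cells, because no simplex of $\wt K$ contains two lifts of the same simplex. With suitable orientations each of these cells covers $D$, with the same local degrees as $f$. This follows by restricting repeatedly to boundaries.

\section{Removing a sheet}

Let $f\colon M\to N$ be a simplicial cover of degree $d\ge2$.

{\bf Definition}\quad A {\sl selection} is a choice of a regular vertex $s(v)$ over each vertex $v$ of $K$. Its {\sl span} $L$ is the full subcomplex of $\wt K$ on the selected vertices.

Given a selection, put
$$U=\bigcup_v D(s(v)),\qquad C=\cl(M-U),\qquad F=U\cap C.$$
Since $L$ is full, $U$ is a regular neighbourhood of $L$, and $F$ is a proper bicollared $(n-1)$--submanifold of $M$. For $x,x'\in F$ write $x\sim x'$ if $f(x)=f(x')$. Define
$$M^*=C/\!\sim,$$
and let $f^*\colon M^*\to N$ be induced by $f$. The simplexes of $C$ embed in $M^*$ and meet in unions of faces. So $M^*$ is a polyhedron, triangulated by one further barycentric subdivision.

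\begin{prop}\label{remove}
\begin{enumerate}
\item[\rm(1)] Let $U_0$ be obtained from $U$ by removing a collar on $F$. Then $f$ embeds $U_0$ as a regular neighbourhood of $f(L)$. If $R=\cl(N-f(U_0))$, then
$$M^*\cong C\cup_F R$$
by a PL homeomorphism which is the identity outside a neighbourhood of $F$.
\item[\rm(2)] The map $f^*$ is a cover of degree $d-1$. Its restriction to the boundary is $(f|\bd M)^*$, formed with the restricted selection.
\item[\rm(3)] If $f$ is generic then so is $f^*$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $s(v)$ is regular, $f$ maps $D(s(v))$ isomorphically onto $D(v)$. Hence each $n$--simplex of $K'$ has exactly one lift in $U$.

(1) Let $x\in U-F$. Every $n$--simplex of $K'$ containing $f(x)$ has a lift containing $x$, and this must be its lift in $U$. So no other point of $U$ lies over $f(x)$. It follows that $f$ induces a homeomorphism $U/\!\sim\ \to N$, and that it is an open embedding on $U-F$. This proves the first statement and shows that
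$$R\cong (F\times[0,1])/\!\sim,$$
where the identifications are made in $F\times0$.

Now $F$ also has a collar in $C$, and the image of that collar in $M^*$ is the same quotient. The resulting homeomorphism with $R$ is PL, because its graph is a PL image of $F\times[0,1]$. So $M^*$ is obtained from $C$ by replacing a collar on $F$ by $R$. In particular it is a manifold.

(2) An $(n-1)$--simplex of $f(F)$ is a face of two $n$--simplexes $A,B$ of $K'$. It has exactly two lifts in $F$, namely the faces of the lifts of $A$ and $B$ in $U$. The simplexes of $C$ on the other sides of these faces lie over $B$ and $A$ respectively. They become adjacent in $M^*$, with matching orientations. Hence $M^*$ is oriented and $f^*$ preserves orientation. Its boundary is the image of $C\cap\bd M$, which is the preimage of $\bd N$. Each $n$--simplex has lost one lift.

The dual cell of an interior vertex misses $\bd M$, and that of a boundary vertex meets $\bd M$ in its dual cell there. So the construction restricts to the same construction on the boundary.

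(3) Let $\sigma$ be a $j$--simplex of $K$. Consider the points $y\in\Int\sigma$ which lie in exactly $m$ of the cells $D(v)$. They form a set of dimension $j-m+1$. At most $m$ points over such a $y$ lie in $U$, and regular points outside $U$ remain regular for $f^*$. The defect of $f^*$ therefore satisfies
$$\nu^*(y)\le(d-1)-(d-\nu(y)-m)=\nu(y)+m-1\le n-(j-m+1),$$
since $\nu(y)\le n-j$. This is the required inequality. The same count applies on the boundary.
\end{proof}

\section{Selections and trees}

Proposition \ref{remove} is useful when the span has no topology. We first make the span discrete and then join it up.

\subsection*{A colouring lemma}

\begin{lem}\label{colour}
Let $\sigma$ be a $j$--simplex and $J$ a subdivision of $\bd\sigma$. Suppose that some vertices of $J$ are coloured from $\{0,\dots,j\}$, and that no edge has both ends of the same colour $i<j$. Then $J$ extends, as a full subcomplex, to a subdivision of $\sigma$ whose interior vertices are coloured from $\{0,\dots,j\}$ so that no edge outside $J$ has both ends of the same colour.
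\end{lem}

\begin{proof}
Start with the cone $w*J$, and give $w$ colour 0. For $i=0,\dots,j-1$ in turn, star every edge with both ends of colour $i$, and give the new vertices colour $i+1$. No edge of $J$ is starred. Every new edge has a new vertex at one end, so $J$ stays full, and after step $i$ no edge has both ends of the same colour $\le i$.

Say that a simplex $\alpha\in J$ has {\sl type $i$} if it has $i$ vertices, coloured $0,\dots,i-1$. The empty simplex has type 0. By hypothesis a simplex of $J$ has at most one face of type $i$, for each $i\le j$.

We claim that each interior vertex of colour $i$ lies in the interior of $w*\alpha$ for some $\alpha$ of type $i$, and that there is at most one such vertex $w_\alpha$ for each $\alpha$. This is clear for $i=0$. Suppose it holds for $i$. Every edge lies in a simplex of the original cone, so no two interior vertices of colour $i$ are adjacent. An edge outside $J$ with both ends of colour $i$ therefore joins some $w_\alpha$ to a vertex $u$ of $J$ for which $\alpha*u\in J$. If $i<j$, then $\alpha*u$ has type $i+1$, it determines the edge, and the midpoint of the edge is interior to $w*\alpha*u$. This proves the claim for $i+1$.

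For $i=j$ there is no such edge, since $\alpha*u$ would be a $j$--simplex of $J$.
\end{proof}

\subsection*{Finding a tree}

\begin{prop}\label{tree}
Let $f\colon M\to N$ be a generic cover of degree $d\ge n+1$, where $n\ge3$ and $M$ is connected.
\begin{enumerate}
\item[\rm(1)] If $N$ is closed then, after subdivision, there is a selection whose span is a tree.
\item[\rm(2)] Suppose that a component $S$ of $\bd M$ maps homeomorphically onto $\bd N$. Then, after subdivision, there is a selection whose span consists of $S$ with trees attached, each at a single vertex.
\end{enumerate}
\end{prop}

\begin{proof}
Put $S=\emptyset$ in case (1). The points of $S$ are regular. Fix triangulations $\wt K$ and $K$ with $\bd K$ full in $K$. Call a selection for a subdivision {\sl sparse} if its span is the union of $S$ and a graph, and becomes a forest when $S$ is shrunk to a point. We need a sparse selection with connected span.

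{\bf Step 1}\quad {\sl There is a selection whose span is $S$ together with isolated vertices.}

Over $\bd K$ select the vertices of $S$. We subdivide the other simplexes of $K$ in order of increasing dimension, selecting as we go, so that every edge joining selected vertices lies in $S$.

Let $\sigma$ be a $j$--simplex of $K$, not in $\bd K$, whose boundary has been dealt with. It has at least $d-n+j\ge j+1$ regular lifts. Choose $j+1$ of them, $\wt\sigma_0,\dots,\wt\sigma_j$. Give a vertex $u$ of the subdivided boundary the colour $i$ if $s(u)\in\wt\sigma_i$. It receives at most one colour, because $s(u)$ is regular.

An edge with both ends of colour $i$ lifts to an edge of $\wt\sigma_i$ joining selected vertices, and this lift lies in $S$. Now $\sigma\cap\bd N$ is at most a single face. Its lift in $S$ consists of regular points, so it meets only one lift of $\sigma$. Thus at most one colour occurs on such edges, and we number that colour $j$.

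Apply lemma \ref{colour}, and lift each new vertex of colour $i$ to $\wt\sigma_i$. A new edge joining selected vertices would have an end over $\Int\sigma$. It would then lie in some $\wt\sigma_i$, and its image would have both ends of colour $i$. So there is no such edge.

{\bf Step 2}\quad {\sl We may assume that every $n$--simplex of $\wt K$ contains a selected vertex.}

If $\wt\sigma$ contains none, star one of the small $n$--simplexes in $f(\wt\sigma)$ and lift the new vertex to $\wt\sigma$. This adds an isolated vertex to the span.

{\bf Step 3}\quad {\sl Joining two components.}

Let $Z$ be the union of two $n$--simplexes of $\wt K$ with a common $(n-1)$--face. Then $Z$ is a ball and $f|Z$ is injective. Suppose that two components of the span $L$ of a sparse selection meet $Z$.

Since $L$ is full, each $n$--simplex of the current subdivision meets at most one component. Choose a shortest chain $\rho_0,\dots,\rho_k$ of such $n$--simplexes in $Z$, with $\tau_i=\rho_{i-1}\cap\rho_i$ of dimension $n-1$, such that $\rho_0$ and $\rho_k$ meet different components. By minimality $\rho_1,\dots,\rho_{k-1}$ miss $L$. All the $\tau_i$ miss $L$ as well; for $k=1$ this is because $\tau_1$ lies in both $\rho_0$ and $\rho_1$. So $\rho_0$ meets $L$ in the vertex $a$ opposite $\tau_1$, and $\rho_k$ meets $L$ in the vertex $b$ opposite $\tau_k$.

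Star $f(\tau_1),\dots,f(\tau_k)$ in turn, and select the new vertices $w_i\in\tau_i$. The starred simplexes have dimension $n-1\ge2$ and are not in $\bd N$, so no simplex of $L$ is subdivided. Since $f|Z$ is injective, the $\tau_i$ are the only faces starred in $Z$. The neighbours of $w_i$ lie in $\rho_{i-1}\cup\rho_i$, and the selected ones are exactly $w_{i-1}$ and $w_{i+1}$, where $w_0=a$ and $w_{k+1}=b$. The span therefore gains just the arc $a\,w_1\cdots w_k\,b$. The new selection is sparse and its span has one component fewer.

Repeat step 3 until each $Z$ meets only one component of the span. By step 2 and the connectivity of $M$, the span is then connected.
\end{proof}

\begin{cor}\label{cap}
Let $f\colon W\to D^n$ be a generic cover of degree $d\ge n+1$, with $n\ge3$ and $W$ connected. Suppose that a component $S$ of $\bd W$ maps homeomorphically onto $\bd D^n$. Then $f|(\bd W-S)$ extends to a generic cover $W\cup_SD^n\to D^n$ of degree $d-1$.
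\end{cor}

\begin{proof}
Apply proposition \ref{remove} to the selection given by \ref{tree}(2). The span collapses to $S$, so $U$ is a collar on $S$, disjoint from the rest of $\bd W$. Likewise $f(U_0)$ is a collar on $\bd D^n$, so $R$ is a ball. Thus $W^*$ is $W$ with $S$ capped off.
\end{proof}

\section{Generic covers}

We shall regard a cover as a mock bundle over the dual cells, in the sense of \cite{BRS}, and rebuild it one block at a time. The next lemma supplies the blocks.

\begin{lem}\label{ext}
Let $\wt D$ and $D$ be $c$--balls, $c\ge1$. Every generic cover $g\colon\bd\wt D\to\bd D$ extends to a generic cover $\wt D\to D$.
\end{lem}

\begin{proof}
Homeomorphisms of spheres extend over balls, so it is enough to extend $g$ over some ball. Let $e$ be the degree of $g$. If $e\le c$, the cone on $g$ is generic, since the defect at the cone point is at most $e$. This includes the case $c=1$.

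Let $p\colon D^2\to D^2$ be a simple cover of degree $e$, for example a PL model of the polynomial $z^e-ez$ over a large disc. If $c=2$ then $g$ is equivalent to the boundary of $p$. If $c=3$ we use the theorem of L\"uroth and Clebsch (see \cite{BE2}): two simple covers $S^2\to S^2$ of the same degree differ by orientation preserving homeomorphisms of source and target. So $g$ is equivalent to the boundary of the generic cover $p\times\id_I$.

Now let $c\ge4$ and $e>c$, and use induction on $e$. Write $\Sigma=\bd\wt D$ and $S=\bd D$. By \ref{tree}(1) there is a selection for $g$ whose span is a tree $L$. By \ref{remove}, $g^*\colon\Sigma^*\to S$ is generic of degree $e-1$. Moreover $\Sigma^*$ is a sphere, since here $C$ and $R$ are complements of balls in spheres.

Consider the generic cover
$$G=(g\sqcup\id)\times\id\colon(\Sigma\sqcup S)\times I\longrightarrow S\times I.$$
Triangulate $S\times I$ with the given triangulation at both ends and no further vertices. Over $S\times0$ select the vertices of the trivial sheet, and over $S\times1$ select those of $L\times1$. The span is $(S\times0)\sqcup(L\times1)$. By \ref{remove}, $G^*$ is a generic cover which equals $g$ over $S\times0$ and $g^*\sqcup\id$ over $S\times1$.

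We identify its total space $X$ using \ref{remove}(1). The neighbourhood $U$ is the disjoint union of a collar and a ball which meets the boundary in a $(c-1)$--ball. So $R$ and the two components of $C$ are all copies of $S\times I$. One component of $C$ is attached to $R$ along a boundary sphere, and the other along a $(c-1)$--ball. Hence $X$ is a boundary connected sum of two copies of $S\times I$, that is, a $c$--sphere with three holes.

By induction $g^*$ extends to a generic cover of balls. Attach this cover and an identity map to $G^*$ over $S\times1$. Two of the holes are filled, and we obtain a generic cover of a ball by a ball, with boundary $g$.
\end{proof}

\begin{prop}\label{generic}
Let $f\colon M\to N$ be a cover.
\begin{enumerate}
\item[\rm(1)] If $f|\bd M$ is generic, then $f$ is homotopic rel $\bd M$ to a generic cover $f'$. If $M$ is closed, $f'$ can be taken concordant to $f$.
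\item[\rm(2)] If $f|\bd M$ is simple, then $f$ is homotopic rel $\bd M$ to a simple cover.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We define $f'$ on the dual cells by induction on dimension. Each cell will cover the same cell as it does under $f$, with the same orientations and degree. For each dual cell $D$ of $N$, the defect of the cover $f'\colon f^{-1}(D)\to D$ will satisfy
$$\dim\{y\in\Int D:\nu(y)\ge k\}\le\dim D-k\qquad\text{for all }k\ge1.\eqno(*)$$

On $\bd M$ and on the 0--cells put $f'=f$. A dual cell of $\bd K$ meets a simplex of codimension $k$ in $\bd K$ in a set of codimension at least $k$. So $(*)$ holds on the boundary.

Let $D$ be any other cell, of dimension $c$, and let $\wt D_1,\dots,\wt D_r$ be the cells over it. By $(*)$ for the faces of $D$, each cover $\bd\wt D_i\to\bd D$ is generic. Extend it to a generic cover $g_i\colon\wt D_i\to D$ by lemma \ref{ext}.

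Suppose that $g_1\sqcup\dots\sqcup g_{i-1}$ satisfies $(*)$, with defect $\nu'$, and let $\nu''$ be the defect of $g_i$. Compose $g_i$ with a homeomorphism of $D$, fixed on $\bd D$, which puts all the sets $\{\nu''\ge b\}$ in general position in $\Int D$ with respect to all the sets $\{\nu'\ge a\}$. (Take $D$ convex, triangulate it with $\bd D$ full and the former sets as subcomplexes, and move the interior vertices slightly.) Each intersection then has dimension at most $c-a-b$ in $\Int D$. Since defects add, $g_1\sqcup\dots\sqcup g_i$ satisfies $(*)$. This completes the induction.

Local degrees are unchanged by restriction to cells, so $(*)$ shows that $f'$ is generic. Both $f$ and $f'$ carry each cell into the same ball, so they are homotopic rel $\bd M$. If $M$ is closed, a concordance is obtained by coning over the balls $\wt D\times I$ in order of increasing dimension.

(2) Treat the cells of dimension at most 2 as in (1), and extend over the others by coning. The cone points have codimension at least 3, so $(*)$ holds for $k=3$ at every stage.
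\end{proof}

\section{Covers of the ball}

\begin{thm}\label{ball}
Let $W$ be a connected $n$--manifold, $n\ge2$. Every cover $g\colon\bd W\to\bd D^n$ of degree $d\ge n$ extends to a cover $W\to D^n$.
\end{thm}

\begin{proof}
First let $n=2$. Cone off each circle of $\bd W$ to get a cover of $D^2$ by discs. Cutting two sheets along the lifts of a small arc, and regluing crosswise, adds a tube between them. Since $d\ge2$, we can use such tubes to make the surface connected and of any genus. It is then homeomorphic to $W$ rel boundary.

Now let $n\ge3$. We may assume that $g$ is generic, by placing a concordance from \ref{generic}(1) in a collar. Take $D^n$ to be convex, with a smaller concentric copy $D_1$. Map a collar on $\bd W$ to $\cl(D^n-D_1)$ by $g\times\id$. Triangulate the rest of $W$ so that its boundary is full and the map is linear on each boundary simplex. Send the interior vertices to points of $D_1$ in general position and extend linearly. The resulting map $f$ embeds each $n$--simplex, but it may reverse the orientation of some of them, say $\sigma_1,\dots,\sigma_k$.

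Replace each $\sigma_i$ by $\cl(D^n-f(\sigma_i))$, attached along $\bd\sigma_i$ using $f$, and map this piece to $D^n$ by inclusion. Since $f|\sigma_i$ reversed orientation, the orientation which the piece inherits from $D^n$ agrees with that of the rest of $W$. The piece is a copy of $\bd\sigma_i\times I$. We therefore obtain a cover
$$W^\circ\longrightarrow D^n$$
of degree $d+k$, where $W^\circ$ is $W$ with $k$ open balls removed. It restricts to $g$ on $\bd W$ and to a homeomorphism on each new boundary sphere. In particular it is generic on the boundary.

Make this cover generic using \ref{generic}(1). Then cap off the $k$ new spheres one at a time using corollary \ref{cap}, which applies because the degrees $d+k,\dots,d+1$ are all at least $n+1$. The result is a cover $W\to D^n$ extending $g$.
\end{proof}

\begin{cor}\label{sphere}
For $d\ge n\ge2$, every closed connected $n$--manifold $M$ is a generic, and hence simple, $d$--fold branched cover of $S^n$.
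\end{cor}

\begin{proof}
Map $d$ disjoint balls in $M$ homeomorphically onto a hemisphere, preserving orientation. Map the rest of $M$ to the other hemisphere by theorem \ref{ball}, and apply \ref{generic}(1).
\end{proof}

\section{General targets and classification}

Call $f\colon(M,\bd M)\to(N,\bd N)$ {\sl admissible of degree $d$} if it restricts to a cover of the boundaries and $f_*[M,\bd M]=d[N,\bd N]$. We first turn an admissible map into a cover by adding tubes to $M$, and then remove the tubes.

\subsection*{Adding tubes}

A {\sl stabilisation} of $f$ is the result of finitely many moves of the following two kinds.
\begin{enumerate}
\item[(i)] A homotopy rel boundary.
\item[(ii)] A 0--surgery: attach an oriented 1--handle to $M\times I$ along two balls in $\Int M\times1$, extend the map to $N$ over the handle, and restrict to the new end.
\end{enumerate}

\begin{prop}\label{stable}
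Every admissible map of $n$--manifolds of degree $d\ge\max(n,1)$ has a stabilisation which is a cover.
\end{prop}

\begin{proof}
We use induction on $n$. For $n=0$, move (ii) deletes two points of opposite sign over the same point of $N$, and the result is clear.

Suppose that $N$ is a ball. Then any two maps to $N$ which agree on $\bd M$ are homotopic rel $\bd M$. If $n\ge2$, make $M$ connected by 0--surgeries and apply theorem \ref{ball}. If $n=1$, the orientations force each arc of $M$ to run from one end of $N$ to the other. Join the circles of $M$ to one of these arcs, and map each arc homeomorphically.

In general we use a second induction, on the number of handles in a decomposition of $N$. Write $N=N_1\cup_HN_2$, where $N_2$ is the last handle and $H$ is its attaching region. Make $f$ PL, and replace $H$ by a generic level of a bicollar. Then $V=f^{-1}(H)$ is a proper bicollared hypersurface, and
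$$M=M_1\cup_VM_2,\qquad f(M_i)\subset N_i,\qquad f(V)\subset H.\eqno(**)$$
The map $V\to H$ is admissible of degree $d$. By the first induction it has a stabilisation which is a cover.

Each move on $V$ can be extended to a move on $M$ which preserves the structure $(**)$. For (i), apply homotopy extension to each $M_i\to N_i$. For (ii), let $h$ be the 1--handle attached to $V$, with feet $A\subset\Int V$. Attach $h\times[-1,1]$ to $M\times I$ along $A\times[-1,1]$, using the bicollar on $V$. Each half of this handle retracts onto the union of $h\times0$ and the corresponding half of $A\times[-1,1]$. So the map extends over the handle, sending one half into $N_1$ and the other into $N_2$. The new manifold is divided as in $(**)$ by the surgered $V$.

We may thus assume that $V\to H$ is a cover. Then both maps $M_i\to N_i$ are admissible of degree $d$. Stabilise them to covers, using the second induction for $N_1$ and the case of a ball for $N_2$, and glue along $V$.
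\end{proof}

\subsection*{Removing the tubes}

We need one case of Zeeman's engulfing theorem \cite[chapter 7]{Ze}: a null-homotopic finite graph in the interior of a connected manifold of dimension at least 4 lies in the interior of a ball.

\begin{proof}[Proof of the Branched Cover Theorem]
By lifting $f$ to the finite covering of $N$ which corresponds to $f_*\pi_1M$, we may assume that $f$ is $\pi_1$--surjective and that $d\ge n$. It is enough to find a cover homotopic to $f$ rel $\bd M$. The statement about simple covers then follows from \ref{generic}(2), applied over the original $N$.

Let $f'\colon M'\to N$ be a stabilisation of $f$ which is a cover. The moves give a cobordism $Y$ from $M$ to $M'$, formed by attaching some number $k$ of disjoint 1--handles to $M\times I$. They also give a map $Y\to N$ which extends $f$ and $f'$ and is constant along each interval of $\bd M\times I$. In particular $f'$ is $\pi_1$--surjective, even when restricted to the part of $M'$ outside the handles.

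Choose disjoint circles $c_1,\dots,c_k$ in $\Int M'$ such that $c_i$ runs once over the $i$th handle and misses the others. By $\pi_1$--surjectivity we can choose them so that each $f'(c_i)$ is null-homotopic. Let $x_1,\dots,x_d$ be the points over an interior point of $N$ outside the branch set. For the same reason we can join $x_1$ to each other $x_j$ by a path whose image is a null-homotopic loop.

Move the images of all these curves off the branch set and into general position, and lift the movement. Since $n\ge4$, this changes the $c_i$ only by an isotopy. The images now form a null-homotopic graph, consisting of $k$ circles and a wedge of $d-1$ circles. It lies in the interior of a ball $B\subset\Int N$. Take $\bd B$ at a generic level of a collar, so that $W=(f')^{-1}(B)$ is a manifold which covers $B$. Every component of $W$ contains some $x_j$, so $W$ is connected.

The circles $c_i$ lie in $\Int W$, and they have product neighbourhoods because $W$ is oriented. Let $W'$ be obtained by surgery on them. It is connected, so by theorem \ref{ball} the cover $f'|\bd W$ extends to a cover $W'\to B$. Together with $f'$ outside $W$, this gives a cover $f''\colon M''\to N$, where $M''$ is the surgered manifold.

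Since $B$ is contractible, $f'$ and $f''$ extend over the trace of the surgeries. The 2--handles of this trace cancel the 1--handles of $Y$. So the union of $Y$ and the trace is homeomorphic to $M\times I$ rel $M\times0\cup\bd M\times I$. The map on this union is a homotopy rel $\bd M$ from $f$ to a cover.
\end{proof}

\subsection*{Classification of coloured singular links}

\begin{proof}[Proof of the Classification Theorem]
(1) A cobordism of links gives a bordism of the covers, so the map is well defined. Stabilisation does not change the bordism class of a map. By \ref{stable} and \ref{generic}(2), every class of degree $d$ is therefore represented by a simple cover.

Suppose that two simple $d$--fold covers are joined by a bordism $Y\to N$. Choose a function $Y\to I$ which is 0 on one end and 1 on the other. Together these give an admissible map $Y\to N\times I$ of degree $d\ge n+1$. By \ref{stable} and \ref{generic}(2) we can replace it by a simple cover with the same boundary. This is a cobordism of the links.

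For the last sentence use the splitting $\Omega_n^{SPL}(S^n)=\Omega_n^{SPL}\oplus\mathbb Z$, in which the second coordinate is the degree.

(2) By the Branched Cover Theorem each homotopy class contains a simple cover. Concordant covers are clearly homotopic. Conversely, a homotopy between two simple covers gives a $\pi_1$--surjective admissible map $M\times I\to N\times I$ of degree $d\ge n+1$. The Branched Cover Theorem in dimension $n+1$ turns it into a concordance.
\end{proof}

{\bf Remark}\quad The existence halves of (1) and (2) used only $d\ge n$. The extra sheet is used for uniqueness, because a cobordism has dimension $n+1$.

\end{document}
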